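\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\newcommand{\ee}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ind}{{\mathbf 1}}
\renewcommand{\Re}{\operatorname{Re}}
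\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}

\title{Sums of four squares with restricted variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a product of bounded functions of the variables has mean close to zero over the representations of~$n$ as a sum of four squares, as soon as one of the functions has small Gowers $U^3$ norm. This gives the asymptotic formula in Waring's problem with digital restrictions for four squares, the least possible number. It also gives the asymptotic formula for four squares of $n^\ee$-friable integers, and applies to the problem of a prime and two squares. All of these follow from a general bound for sums over the lattice points of a circle, on average against a sieve weight.
\end{abstract}

\maketitle

\section{Introduction}

By Jacobi's formula, the number~$r_4(n)$ of integer solutions of
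\begin{equation}\label{eq:lagrange}
x_1^2+x_2^2+x_3^2+x_4^2=n
\end{equation}
is eight times the sum of the divisors of~$n$ which are not multiples of~$4$. In particular, if~$\sigma(n)$ denotes the sum of all the divisors of~$n$, then
\begin{equation}\label{eq:jacobi}
3\sigma(n)\leq r_4(n)\leq 8\sigma(n) \qquad (8\nmid n).
\end{equation}
We are concerned with the number of solutions whose coordinates lie in prescribed sets. With five or more squares, the circle method reduces such a question to estimates for Weyl sums. With four squares this reduction fails. Kloosterman's refinement~\cite{Kloosterman} relies on Poisson summation in the variables, so that it accommodates congruences and size conditions, but not general restrictions.

The example we have chiefly in mind is \emph{Waring's problem with digital restrictions}. Let~$s_q(x)$ be the sum of the digits of~$x$ in base~$q$. Thuswaldner and Tichy~\cite{TT} obtained the asymptotic formula for the number of representations~$n=x_1^k+\dotsb+x_s^k$ subject to
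\begin{equation}\label{eq:digits}
s_{q_i}(x_i)\equiv b_i \pmod{m_i} \qquad (1\leq i\leq s),
\end{equation}
where~$(m_i,q_i-1)=1$, provided that~$s>2^k$. The problem was taken further in~\cite{PT,Eminyan}. For squares, to our knowledge, the formula has been available only from five variables on.

We prove it here with four variables. In fact, the only property of the conditions~\eqref{eq:digits} that we need is a bound for a Gowers norm.

\subsection*{Statement of results}

Let~$\cC$ denote complex conjugation. The Gowers norm of a finitely supported function~$f:\ZZ\to\CC$ is given by
$$ \|f\|_{U^3}^8=\sum_{x\in\ZZ}\ \sum_{h\in\ZZ^3}\ \prod_{\tau\in\{0,1\}^3}\cC^{|\tau|}f(x+\tau\cdot h). $$
The indicator function of~$[-\sqrt n,\sqrt n]$ has norm of order~$n^{1/4}$.

\begin{definition}
A function~$f:\ZZ\to\CC$ is \emph{$(n,\delta)$-uniform} if it is supported in~$[-\sqrt n,\sqrt n]$, and satisfies~$|f|\leq 1$ and~$\|f\|_{U^3}\leq\delta n^{1/4}$.
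\end{definition}

Our main theorem requires uniformity in a single variable.

\begin{theorem}\label{th:main}
There is an absolute constant~$c>0$ with the following property. Let~$n\geq 2$ and~$1/n\leq\delta\leq 1/2$, and let~$f$ be $(n,\delta)$-uniform. Then for all~$g:\ZZ\to\CC$ and~$G:\ZZ^2\to\CC$ with~$|g|,|G|\leq 1$, we have
$$ \sum_{x_1^2+x_2^2+x_3^2+x_4^2=n} f(x_1)g(x_2)G(x_3,x_4)\ll\frac{\sigma(n)}{(\log 1/\delta)^{c}}. $$
The implied constant is absolute.
\end{theorem}

A sequence is \emph{automatic} if its $x$-th term is the output of a finite automaton reading the digits of~$x$ in some base. We call a sequence \emph{well distributed with mean~$\alpha$} if it has mean value~$\alpha$ along every infinite arithmetic progression. From now on,~$\sum^*$ denotes a sum over the solutions of~\eqref{eq:lagrange} in positive integers.

\begin{theorem}\label{th:automatic}
Let~$a_1,\dotsc,a_4$ be automatic sequences, in arbitrary bases, which are well distributed with means~$\alpha_1,\dotsc,\alpha_4$. Then for~$n\geq 2$ with~$8\nmid n$,
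$$ {\sum}^*\, a_1(x_1)a_2(x_2)a_3(x_3)a_4(x_4)=\frac{r_4(n)}{16}\big\{\alpha_1\alpha_2\alpha_3\alpha_4+O((\log n)^{-c})\big\}. $$
The constant~$c>0$ is absolute, and the implied constant depends on the sequences.
\end{theorem}

By a theorem of Gelfond~\cite{Gelfond}, the indicator of the condition~\eqref{eq:digits} is well distributed with mean~$1/m_i$ when~$(m_i,q_i-1)=1$. Hence the number of solutions of~\eqref{eq:lagrange} in positive integers satisfying~\eqref{eq:digits} is
$$ \frac{r_4(n)}{16\,m_1m_2m_3m_4}\big\{1+O((\log n)^{-c})\big\} \qquad (8\nmid n). $$
For instance, every large~$n$ not divisible by~$8$ is a sum of four squares of integers having an even number of ones in binary, and these account asymptotically for one sixteenth of all representations.

Theorem~\ref{th:main} applies equally to multiplicative restrictions. Let~$P^+(x)$ be the largest prime factor of~$x$, with~$P^+(1)=1$, and let~$\rho$ be Dickman's function.

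\begin{theorem}\label{th:multiplicative}
Let~$n\to\infty$ with~$8\nmid n$.
\begin{enumerate}[(i)]
\item For each fixed~$u\geq 1$, the number of solutions of~\eqref{eq:lagrange} in positive integers with~$P^+(x_1x_2x_3x_4)\leq n^{1/(2u)}$ is asymptotic to~$\rho(u)^4r_4(n)/16$.
\item Let~$f_1,\dotsc,f_4$ be bounded by~$1$. If~$f_1$ is a fixed multiplicative function which is well distributed with mean~$0$, then~$\sum^* f_1(x_1)\dotsm f_4(x_4)=o(r_4(n))$.
\end{enumerate}
\end{theorem}

In particular, the sixteen sign patterns of the Liouville function at~$x_1,\dotsc,x_4$ are asymptotically equally frequent. Regarding~(i), Blomer, Br\"udern and Dietmann~\cite{BBD} obtained a lower bound of the expected order for~$u<\e^{1/3}$, and the existence of a solution for~$u<592/365$. The latter range was extended in~\cite{Waibel}.

Finally, the last two squares may be replaced by a prime. Let~$R(n)$ be the number of solutions of~$n=p+x^2+y^2$ with~$p$ prime and~$x,y\geq 1$. Its asymptotic behaviour was determined by Linnik~\cite{Linnik}, after conditional work of Hooley~\cite{Hooley}.

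\begin{theorem}\label{th:linnik}
Let~$a_1,a_2$ be well distributed automatic sequences with means~$\alpha_1,\alpha_2$. Then for all large~$n$, and an absolute constant~$c>0$,
$$ \ssum{p+x^2+y^2=n\\ x,y\geq 1}a_1(x)a_2(y)=R(n)\big\{\alpha_1\alpha_2+O((\log n)^{-c})\big\}. $$
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}[1-]
\item Four is the least possible number of squares, since no integer~$n\equiv 7\pmod 8$ is a sum of three. A condition at the prime~$2$ is also necessary, since~$2\cdot 4^j$ is not a sum of four positive squares.

\item The $U^3$ norm in Theorem~\ref{th:main} cannot be replaced by the $U^2$ norm. This is seen by giving each variable the weight~$\e(\sqrt2x^2)$, where~$\e(t)=\e^{2\pi it}$.

\item For automatic sequences which are not well distributed, we show that each may be replaced by its structured part in the sense of~\cite{BKM}, with the same error term; see Section~\ref{sec:applications}.

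\item We save only a small power of a logarithm. The theorems therefore say nothing about sparse sets, such as the primes or the integers with a missing digit.
\end{enumerate}
\end{remarks}

\subsection*{Context and overview}

Lagrange's equation has long been studied with almost prime or friable variables by combining Kloosterman's method with sieves; see~\cite{BF,BBD}. Two very recent preprints treat neighbouring questions. Guria, Sharma and Singh~\cite{GSS} consider quadric surfaces weighted by arbitrary coefficients, and~\cite{FourPrimes}, on sums of four squares of primes, also draws on the theory of Gowers norms. We use no result from either. We have not compared our argument with theirs in detail, and we claim no priority for the idea of applying Gowers norms to~\eqref{eq:lagrange}. Our object is the count of all solutions, for each individual~$n$, with an arbitrary weight on every variable.

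We group the solutions according to~$m=x_1^2+x_2^2$, and look for cancellation on each circle. Replacing some Gaussian prime factors of~$z=x_1+ix_2$ by their conjugates permutes the lattice points of the circle. This is the source of the angular equidistribution of such points (see~\cite{EH}). We average over these permutations and apply the Cauchy--Schwarz inequality, in the manner of K\'atai's criterion~\cite{Katai}. What remains is a correlation of~$f$ and~$g$ along four linear forms in~$z$. Related reductions to Gowers norms were made by Frantzikinakis and Host~\cite{FH} and by Green and Sawhney~\cite{GS}.

The correlation is weighted by the number of representations of~$n-|z|^2$ as a sum of two squares, and we have no control on the Gowers norms of this weight. Since it is attached to a square, however, it may be replaced by a sieve majorant, as in Hooley's work~\cite{Hooley}. The majorant is then removed by a transference argument of the type introduced by Green and Tao~\cite{GT}. Our majorant is modelled on that of Matthiesen~\cite{Matthiesen}, which builds on an argument of Erd\H{o}s~\cite{Erdos}. It is essential that its mean should have exactly the order of~$\sigma(n)/n$, uniformly in~$n$.

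The majorants are constructed in Section~\ref{sec:majorants}, and the correlations are estimated in Section~\ref{sec:correlations}. Section~\ref{sec:circles} contains the general bound for sums over circles (Proposition~\ref{prop:circles}). We deduce Theorem~\ref{th:main} in Section~\ref{sec:main}, and the other theorems in Section~\ref{sec:applications}.

\section{Sieve majorants}\label{sec:majorants}

We may and do assume that~$n$ exceeds a suitable absolute constant. We put
$$ N=\lfloor\sqrt n\rfloor,\qquad \gamma=10^{-3},\qquad D=n^\gamma. $$
Until Section~\ref{sec:applications}, implied constants are absolute, apart from a dependence on~$\ee$ where it occurs. Let~$\chi$ be the non-principal character modulo~$4$. A prime~$p$ is \emph{split} if~$\chi(p)=1$ and \emph{inert} if~$\chi(p)=-1$. We write~$r(k)$ for the number of representations of~$k$ as a sum of two squares, and identify~$\ZZ^2$ with~$\ZZ[i]$.

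A periodic function on~$\ZZ^s$ extends to~$\prod_p\ZZ_p^s$. We denote by~$\PP$ and~$\EE$ the Haar probability on this group and the associated mean. The components~$z_p\in\ZZ_p^s$ are independent. If~$s\leq 10$, and~$\Phi$ is a sum of periodic functions whose periods are at most~$Q$ and whose sup norms add up to at most~$B$, then
\begin{equation}\label{eq:transfer}
\frac1{|\cB|}\sum_{z\in\cB}\Phi(z)=\EE\Phi+O\Big(\frac{BQ}N\Big)
\end{equation}
for every product~$\cB$ of~$s$ intervals, each containing at least~$N$ integers.

For~$s=2$, let~$v_p=v_p(z)$ be the $p$-adic valuation of~$n-|z|^2$, and let~$\kappa_p=\PP(v_p\geq 1)$. The usual count of points on the conic~$x^2+y^2=n$ modulo prime powers gives, uniformly in~$n$,
\begin{equation}\label{eq:local}
\kappa_p=\frac{1+\chi(p)\ind_{p|n}}p+O\Big(\frac1{p^2}\Big),\qquad \kappa_p\leq\frac2p,\qquad \PP(v_p\geq a)\ll\frac a{p^a}\quad(a\geq 1).
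\end{equation}
For a split prime~$p$, let~$\xi_p(z)$ be the indicator of the condition~$p\,\|\,|z|^2$. Then~$\EE\xi_p=2p^{-1}(1-p^{-1})^2$. Given a set~$\cP$ of split primes not exceeding~$D$, we write
$$ \cL=\sum_{p\in\cP}\frac1p,\qquad \omega(z)=\sum_{p\in\cP}\xi_p(z). $$

\begin{definition}\label{def:admissible}
Let~$1/\log n\leq M\leq\log n$. A function~$\nu:\ZZ\to[0,\infty)$ is an \emph{admissible weight of mass~$M$} for~$\cP$ if~$W(z)=\nu(n-|z|^2)$ has the following properties, with absolute constants.
\begin{enumerate}[(i)]
\item The function~$W$ depends only on the valuations~$v_p$. It is a sum of periodic functions whose periods are at most~$D^7$, and whose sup norms add up to~$O(D^5)$.
\item For squarefree~$d\geq 1$, let~$W^{(d)}$ be the conditional mean of~$W$ given~$(z_p)_{p|d}$. Then
$$ W^{(d)}\ll M\prod_{p|d}C_1(1+v_p). $$
\item We have~$\EE[W2^{-\omega}]\ll M\e^{-\cL}$.
\end{enumerate}
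\end{definition}

The aim of this section is to construct two such weights.

\begin{lemma}\label{le:majorants}
Let~$\cP$ be a set of split primes not exceeding~$D$.
\begin{enumerate}[(a)]
\item There is an admissible weight~$\nu_1$ of mass~$M_1=\prod_{p|n}(1+1/p)$ such that~$r(k)\ll\nu_1(k)$ for every~$k\in[1,n]$ having no divisor~$w^2$ with~$w>D$.
\item If no prime of~$\cP$ divides~$n$, there is an admissible weight~$\nu_2$ of mass~$M_2=\prod_{p|n}(1-\chi(p)/p)$ such that~$\nu_2(p)=\log D$ for every prime~$p>D$.
\end{enumerate}
\end{lemma}

We first bound the divisor function by a short divisor sum. Put~$A=12/\gamma$ and~$D_j=D^{2^{-j}}$, and let
$$ \varpi(d)=\ssum{j\geq 0\\ \log D_j\geq A}2^{-j}\,d^{A/\log D_j}\,\ind_{P^+(d)\leq D_j}. $$
For~$d\leq D$ we have~$1\leq\varpi(d)\leq 2d$.

\begin{lemma}\label{le:divisor}
The number of divisors of a squarefree integer~$\ell\leq n$ is~$\ll\sum_{d|\ell,\ d\leq D}\varpi(d)$.
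\end{lemma}

\begin{proof}
This is clear if~$\ell\leq D$. Otherwise, write~$\ell=p_1\dotsm p_s$ with~$p_1<\dotsb<p_s$. Let~$t\geq 0$ be maximal with~$a=p_1\dotsm p_t\leq D$, and put~$p=p_{t+1}$. Then~$s-t\leq\log n/\log p$. If~$p>D^{1/2}$, then~$2^s\ll 2^t$, and the divisors of~$a$ suffice.

Suppose that~$p\leq D^{1/2}$, so that~$a>D^{1/2}$. Choose~$j\geq 1$ with~$D_{j+1}<p\leq D_j$. The integer~$ap>D$ is a product of distinct primes not exceeding~$p$, so~$p$ is large and~$\log D_j\geq A$. At least half of the~$2^t$ divisors~$d$ of~$a$ exceed~$D^{1/4}$, and each of these satisfies
$$ \varpi(d)\geq 2^{-j}\exp(3\cdot 2^j/\gamma)\geq 2^{2^{j+1}/\gamma}\geq 2^{s-t}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:majorants}]
Fix a smooth function~$\psi:\RR\to[0,1]$, supported in~$[-1,1]$, with~$\psi(0)=1$. In case~(a), let~$\cP'$ be the set of inert primes up to~$D$, and let~$I_p(k)$ be the indicator of~$p\,\|\,k$. In case~(b), let~$\cP'$ be the set of all primes up to~$D$, and let~$I_p(k)$ be the indicator of~$p\mid k$. In both cases, define
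$$ \theta(k)=\Big(\ssum{b\geq 1\\ p|b\Rightarrow p\in\cP'}\mu(b)\psi\Big(\frac{\log b}{\log D}\Big)\prod_{p|b}I_p(k)\Big)^2. $$
We take
$$ \nu_1(k)=\theta(k)\Big(\ssum{w\leq D\\ w^2|k}1\Big)\Big(\ssum{d\leq D\\ d|k}\mu(d)^2\varpi(d)\Big),\qquad \nu_2(k)=\theta(k)\log D, $$
where~$w$ and~$d$ are restricted to have only split prime factors. Property~(i) follows on expanding the sums, and clearly~$\nu_2(p)=\log D$ for~$p>D$.

If~$k\geq 1$ and~$r(k)>0$, then in case~(a) we have~$\theta(k)=1$. Moreover,~$r(k)$ is four times the product of~$v+1$ over the split prime powers~$p^v\|k$. Since~$v+1\leq 2(\lfloor v/2\rfloor+1)$, the bound~$r(k)\ll\nu_1(k)$ follows from Lemma~\ref{le:divisor}, applied to the product of the split primes dividing~$k$.

It remains to check~(ii) and~(iii). Write~$\e^u\psi(u)=\int_\RR\Psi(t)\e^{-itu}\,dt$, where~$\Psi$ decays rapidly. With~$s=(1+it)/\log D$ and~$s'=(1+it')/\log D$, we obtain
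\begin{equation}\label{eq:theta}
\theta=\iint\Psi(t)\Psi(t')\prod_{p\in\cP'}(1-I_p+I_p\beta_p)\,dt\,dt',\qquad \beta_p=(1-p^{-s})(1-p^{-s'}).
\end{equation}
We have~$|\beta_p|\leq\min(4,\,2|s|\log p)$. Separating the primes at~$D^{1/(1+|t|)}$ gives
\begin{equation}\label{eq:beta}
\sum_{p\leq D}\kappa_p|\beta_p|\leq 8\log(1+|t|)+O(1).
\end{equation}
When~$k=n-|z|^2$, the factor at~$p$ in~\eqref{eq:theta} has modulus at most~$4$. By~\eqref{eq:local}, its mean has modulus at most
\begin{equation}\label{eq:factor-sieve}
\exp\big(-\kappa_p+\kappa_p|\beta_p|+O(p^{-2})\big).
\end{equation}

Consider~$\nu_1$. Since~$\theta\geq 0$, we may replace the conditions~$w,d\leq D$ by~$P^+(wd)\leq D$. This gives
$$ W\leq\ssum{j\geq 0\\ \log D_j\geq A}2^{-j}\,\theta\prod_{\substack{p\leq D\\ p\text{ split}}}\Pi_{j,p},\qquad \Pi_{j,p}=\Big(\Big\lfloor\frac{v_p}2\Big\rfloor+1\Big)\big(1+\ind_{v_p\geq 1}\ind_{p\leq D_j}\,p^{A/\log D_j}\big). $$
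Here~$1\leq\Pi_{j,p}\ll 1+v_p$, and by~\eqref{eq:local},
\begin{equation}\label{eq:factor-split}
\EE\,\Pi_{j,p}=1+\kappa_p+\eta_{j,p}+O(p^{-2}),
\end{equation}
where~$\eta_{j,p}=\kappa_p(p^{A/\log D_j}-1)$ for~$p\leq D_j$, and~$\eta_{j,p}=-\kappa_p$ otherwise. Note that~$\sum_p\max(\eta_{j,p},0)\ll 1$.

We insert~\eqref{eq:theta} and take the conditional mean, which factors over the primes. For~$p\mid d$ we use the pointwise bounds, and for~$p\nmid d$ we use~\eqref{eq:factor-sieve} and~\eqref{eq:factor-split}. Restoring the primes dividing~$d$ to the resulting exponential costs a bounded factor for each. By~\eqref{eq:beta} and the decay of~$\Psi$, we find
$$ W^{(d)}\ll\exp\Big(\sum_{p\leq D}\chi(p)\kappa_p\Big)\prod_{p|d}C_1(1+v_p). $$
By~\eqref{eq:local} and the convergence of~$\sum\chi(p)/p$, the exponential is~$\ll M_1$. This proves~(ii). For~(iii), the factor at~$p\in\cP$ is multiplied by~$1-\xi_p/2$. Since~$\Pi_{j,p}\geq 1$, its mean decreases by at least~$\frac12\EE\xi_p=1/p+O(p^{-2})$. The same computation with~$d=1$ then gains a factor~$\e^{-\cL}$.

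For~$\nu_2$, only the factors~\eqref{eq:factor-sieve} occur, and~(ii) follows from
$$ (\log D)\exp\Big(-\sum_{p\leq D}\kappa_p\Big)\ll M_2. $$
If~$p\in\cP$, then~$p\nmid n$, so that~$\xi_p=1$ implies~$I_p=0$. After multiplication by~$1-\xi_p/2$, the factor at~$p$ therefore has mean~$1-\kappa_p-\frac12\EE\xi_p+\kappa_p\beta_p$. This again gains~$\e^{-\cL}$ in total, and proves~(iii).
\end{proof}

\section{Correlations along four linear forms}\label{sec:correlations}

In this section,~$\nu$ is an admissible weight of mass~$M$ and~$W(z)=\nu(n-|z|^2)$. We let~$1/n\leq\delta\leq 1/2$, we let~$f$ be $(n,\delta)$-uniform, and we let~$g$ be bounded by~$1$ and supported in~$[-\sqrt n,\sqrt n]$. We extend~$f$ and~$g$ by zero to~$\RR$, and put
$$ F(z)=f(\Re z)\,g(\Im z). $$
We shall prove the following estimate.

\begin{lemma}\label{le:correlation}
Let~$\zeta,\zeta'\in\QQ(i)$ have modulus~$1$, with~$\zeta/\zeta'\notin\{\pm1,\pm i\}$. Let~$Q\geq 1$ be an integer such that~$Q\zeta$ and~$Q\zeta'$ lie in~$\ZZ[i]$. Then for every~$z_0\in\ZZ[i]$,
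$$ \sum_{z\equiv z_0\ ({\rm mod}\ Q)}W(z)F(\zeta z)\overline{F(\zeta'z)}\ll Q^5Mn\,\delta^{\gamma/64}. $$
\end{lemma}

We need two preliminary lemmas. The first is the standard box inequality.

\begin{lemma}\label{le:box}
Let~$u_1,\dotsc,u_s\in\ZZ^2$, and let~$V,G_1,\dotsc,G_s$ be functions on~$\ZZ^2$ with~$|G_j|\leq 1$ and~$G_j(z+u_j)=G_j(z)$. Suppose that~$VG_1\dotsm G_s$ vanishes for~$|z|>2\sqrt n$. Put~$R=2\sqrt n+N\sum_j|u_j|$ and~$\cB=\ZZ^2\cap[-R,R]^2$. Then
$$ \Big|\sum_zV(z)\prod_{j=1}^sG_j(z)\Big|\leq\sum_{z\in\cB}B(z)^{1/2^s}, $$
where
$$ B(z)=\frac1{N^{2s}}\sum_{h^0,h^1\in\{1,\dotsc,N\}^s}\ \prod_{\tau\in\{0,1\}^s}\cC^{|\tau|}V\Big(z+\sum_jh_j^{\tau_j}u_j\Big)\geq 0. $$
\end{lemma}

\begin{proof}
Replace~$z$ by~$z+\sum_jh_ju_j$ and average over~$h\in\{1,\dotsc,N\}^s$. Only~$z\in\cB$ can contribute. For fixed~$z$, the $j$-th function does not depend on~$h_j$, and~$s$ applications of the Cauchy--Schwarz inequality remove the~$G_j$ in turn.
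\end{proof}

The second lemma shows that the components of~$W$ with large period are negligible in this inequality.

\begin{lemma}\label{le:decomposition}
There is a finite decomposition~$W=\sum_{q\geq 1}W_q$, in which~$W_q$ is real, periodic modulo~$q$, and~$O(Mq)$, with the following property. Let~$T\geq 1$ and~$V=\sum_{q>T}W_q$. Let~$u_1,\dotsc,u_4\in\ZZ^2$ be non-zero, and~$\Delta=\prod_j|u_j|^2$. Then
\begin{equation}\label{eq:tail}
\EE\prod_{\tau\in\{0,1\}^4}V(z^\tau)\ll M^{16}\Delta\,T^{-1/4},\qquad z^\tau=z+\sum_j\tau_jh_ju_j,
\end{equation}
where the mean is taken over~$(z,h)\in\prod_p\ZZ_p^6$.
\end{lemma}

\begin{proof}
For~$a\geq 0$, let~$E_{p,a}$ be the operator which averages~$z_p$ over its class modulo~$p^a$. If~$d$ is the product of the primes dividing~$q$, we define
$$ W_q=\Big(\prod_{p^a\|q}(E_{p,a}-E_{p,a-1})\Big)W^{(d)}. $$
Then~$\sum_{q|Q}W_q$ is the conditional mean of~$W$ given~$z$ modulo~$Q$. Since~$W$ is periodic, we get a finite decomposition of~$W$. The function~$W_q$ does not depend on~$z_p$ if~$p\nmid q$, and it has mean zero in~$z_p$ if~$p\mid q$.

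We claim that, for an absolute constant~$C$,
\begin{equation}\label{eq:pointwise}
|W_q(z)|\ll M\prod_{p^a\|q}\phi_{p,a}(z),\qquad
\phi_{p,a}=\begin{cases}C(\ind_{v_p\geq 1}+1/p)&(a=1),\\ Ca\,\ind_{v_p\geq a-1}&(a\geq 2).\end{cases}
\end{equation}
Indeed,~$W^{(d)}$ is a function of the valuations~$(v_p)_{p|d}$. On functions of~$v_p$, the operator~$E_{p,a}-E_{p,a-1}$ has kernel
$$ k(z,v)=\PP(v_p=v\mid z\bmod p^a)-\PP(v_p=v\mid z\bmod p^{a-1}). $$
By property~(ii), it is enough to bound~$S=\sum_v|k(z,v)|(1+v)$. By~\eqref{eq:local}, the probability of~$v_p\geq b$ on a class modulo~$p^a$ is~$\ll bp^{2a-b}$, whence~$S\ll a$ in all cases. If~$v_p(z)<a-1$, then the valuation is determined modulo~$p^{a-1}$, and~$S=0$. If~$a=1$ and~$v_p(z)=0$, then~$k(z,v)=\ind_{v=0}-\PP(v_p=v)$, and~$S\ll 1/p$. This proves~\eqref{eq:pointwise}, and in particular~$W_q\ll Mq$.

We now expand the left-hand side of~\eqref{eq:tail} as a sum over tuples~$(q_\tau)$ with~$q_\tau>T$. If some prime~$p$ divides exactly one of the~$q_\tau$, the mean over~$z_p$ vanishes. Any other tuple contributes~$\ll M^{16}\prod_pJ_p$, where
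$$ J_p=\EE\prod_{\tau:\,a_\tau\geq 1}\phi_{p,a_\tau}(z^\tau),\qquad p^{a_\tau}\|\,q_\tau. $$
Suppose that~$a=\max_\tau a_\tau\geq 1$. Choose~$\tau$ with~$a_\tau=a$, and~$\tau'\neq\tau$ with~$a_{\tau'}\geq 1$. By~\eqref{eq:local}, we have~$\EE\phi_{p,a}\ll a^2p^{-\max(1,a-1)}$, so that
$$ J_p\ll a^{17}p^{-\max(1,a-1)}. $$
If~$p\nmid\Delta$, we gain a further factor~$1/p$. To see this, take~$(z^\tau,h)$ as variables, choose~$j$ with~$\tau_j\neq\tau'_j$, and fix all variables except~$h_j$. Then~$n-|z^{\tau'}|^2$ is a quadratic polynomial in~$h_j$ with leading coefficient~$-|u_j|^2$. It is divisible by~$p$ with probability at most~$2/p$, and so~$\phi_{p,a_{\tau'}}(z^{\tau'})$ has conditional mean~$\ll a/p$.

Finally, we multiply by~$(q_{(0,0,0,0)}/T)^{1/4}\geq 1$, and drop the conditions~$q_\tau>T$. At most~$(a+1)^{16}$ tuples~$(a_\tau)$ have maximum~$a$. The sum is therefore bounded by~$O(M^{16}T^{-1/4})$ times an Euler product whose factor at~$p\nmid\Delta$ is
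$$ 1+O\Big(\sum_{a\geq 1}a^{33}p^{a/4-1-\max(1,a-1)}\Big)=1+O(p^{-3/2}), $$
and whose factor at~$p\mid\Delta$ is~$O(1)$. This product is~$\ll\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:correlation}]
Let~$L_1,\dotsc,L_4$ be the linear forms~$\Re\zeta z$, $\Im\zeta z$, $\Re\zeta'z$ and~$\Im\zeta'z$. The vectors
$$ u_1=iQ^2\overline\zeta,\qquad u_2=Q^2\overline\zeta,\qquad u_3=iQ^2\overline{\zeta'},\qquad u_4=Q^2\overline{\zeta'} $$
belong to~$Q\ZZ[i]$ and satisfy~$L_j(u_j)=0$. By the hypothesis on~$\zeta/\zeta'$, the numbers~$L_1(u_j)$ are non-zero integers for~$j=2,3,4$. We take~$T=\delta^{-\gamma}\leq D$, and write~$W=V+\sum_{q\leq T}W_q$.

For the contribution of~$V$, we apply Lemma~\ref{le:box} with~$s=4$. The functions~$G_j$ are~$f\circ L_1$, $g\circ L_2$, $\overline f\circ L_3$ and~$\overline g\circ L_4$, the first being multiplied by the indicator of the class~$z_0$. By H\"older's inequality, the contribution is at most
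$$ |\cB|\Big(\frac1{|\cB|}\sum_{z\in\cB}B(z)\Big)^{1/16},\qquad |\cB|\ll Q^4n. $$
Like~$W$, the function~$V$ is a sum of functions of period at most~$D^7$, with sup norms adding up to~$O(D^5)$. By~\eqref{eq:transfer} and a change of variables, the average of~$B(z)$ differs from the left-hand side of~\eqref{eq:tail} by~$O(D^{192}/N)$. Here~$\Delta=Q^{16}$, and so~$V$ contributes
$$ \ll Q^4n\big(M^{16}Q^{16}T^{-1/4}+n^{-0.3}\big)^{1/16}\ll Q^5Mn\,\delta^{\gamma/64}. $$

Now let~$q\leq T$. We split the sum into~$q^2$ classes modulo~$Qq$, on each of which~$W_q$ is constant. On one class, we apply Lemma~\ref{le:box} with~$s=3$ and the vectors~$qu_2,qu_3,qu_4$, the role of~$V$ being played by the restriction of~$f\circ L_1$ to the class. Then~$R\ll Q^2qN$, and~$B(z)\leq\beta(L_1z)$, where
$$ \beta(x)=\frac1{N^6}\sum_{h^0,h^1}\ \prod_{\tau\in\{0,1\}^3}\cC^{|\tau|}f\Big(x+\sum_ja_jh_j^{\tau_j}\Big),\qquad a_j=qL_1(u_{j+1})\in\ZZ\smallsetminus\{0\}. $$
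The function~$\beta$ is non-negative and supported on~$\ZZ$. By Fourier inversion,
$$ \sum_x\beta(x)=\int_{[0,1]^3}\prod_{j=1}^3\Big|\frac1N\sum_{h=1}^N\e(a_jh\vartheta_j)\Big|^2\ \sum_{x\in\ZZ}\sum_{t\in\ZZ^3}\e(\vartheta\cdot t)\prod_\tau\cC^{|\tau|}f(x+\tau\cdot t)\,d\vartheta. $$
Since~$\e(\vartheta_jt_j)=\e(\vartheta_j(x+t_j))\e(-\vartheta_jx)$, the double sum is a Gowers inner product of eight modulations of~$f$. Modulation preserves the $U^3$ norm, so by the Gowers--Cauchy--Schwarz inequality~\cite[Appendix~B]{GT} this sum has modulus at most~$\|f\|_{U^3}^8$. Hence
$$ \sum_x\beta(x)\leq N^{-3}\|f\|_{U^3}^8\ll\delta^8N. $$
Each value of~$L_1$ is taken~$O(R)$ times on~$\cB$. By H\"older's inequality,
$$ \sum_{z\in\cB}B(z)^{1/8}\ll R^{7/4}(R\,\delta^8N)^{1/8}\ll Q^4q^2n\,\delta. $$
Multiplying by~$O(Mq)$, and summing over the classes and over~$q\leq T$, we obtain~$O(Q^4T^6Mn\,\delta)$. This is acceptable.
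\end{proof}

\section{Conjugating prime factors}\label{sec:circles}

We can now show that there is cancellation on most circles, when these are counted with an admissible weight.

\begin{proposition}\label{prop:circles}
Let~$1/n\leq\delta\leq 1/2$ and~$Y=\exp(\sqrt{\log 1/\delta})$. Let~$\cP$ be a set of split primes not exceeding~$Y$, and let~$\nu$ be an admissible weight of mass~$M$ for~$\cP$. If~$f$ is $(n,\delta)$-uniform and~$|g|\leq 1$, then
$$ \sum_{0\leq m\leq n}\nu(n-m)\Big|\sum_{x^2+y^2=m}f(x)g(y)\Big|\ll Mn\,\e^{-c_1\cL}, $$
where~$c_1>0$ is absolute.
\end{proposition}

The proof occupies the rest of this section. We may assume that~$g$ is supported in~$[-\sqrt n,\sqrt n]$, and we keep the notation~$W$ and~$F$ of Section~\ref{sec:correlations}. Let~$\cB_0=\ZZ^2\cap[-2\sqrt n,2\sqrt n]^2$. By~\eqref{eq:transfer} and property~(ii) with~$d=1$,
\begin{equation}\label{eq:mass}
\sum_{z\in\cB_0}W(z)\ll Mn.
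\end{equation}
We may therefore assume that~$\cL$ is large. Since~$\cL\ll\log\log 1/\delta$, we have
\begin{equation}\label{eq:small}
Y^{O(\cL)}\ll_\ee\delta^{-\ee}\leq n^\ee.
\end{equation}

Let~$\cA_J$ be the set of products of~$J$ distinct primes of~$\cP$, and for~$a\in\cA_J$ put~$\xi_a=\prod_{p|a}\xi_p$. This function is periodic modulo~$a^2$. By~\eqref{eq:local}, we have~$\EE[(1+v_p)\xi_p]\ll 1/p$. Property~(ii) thus gives, for an absolute constant~$C_2\geq 1$,
\begin{equation}\label{eq:moments}
\sum_{a\in\cA_J}\EE[W\xi_a]\ll M\frac{(C_2\cL)^J}{J!}\leq M\Big(\frac{\e C_2\cL}J\Big)^J\qquad(J\geq 1).
\end{equation}

\subsection{Circles with few small prime factors}

The quantity~$\omega(z)$ depends only on~$m=|z|^2$. We first treat the circles with~$\omega<\cL$. Let~$J$ be the least even integer exceeding~$\e^2C_2\cL$, and put
$$ \Sigma(z)=\sum_{j=0}^J\Big(-\frac12\Big)^j\sum_{a\in\cA_j}\xi_a(z). $$
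The Bonferroni inequalities for the product~$2^{-\omega}=\prod_{p\in\cP}(1-\xi_p/2)$ give
$$ 2^{-\omega}\leq\Sigma\leq 2^{-\omega}+\sum_{a\in\cA_{J+1}}\xi_a. $$
By property~(iii) and~\eqref{eq:moments}, it follows that~$\EE[W\Sigma]\ll M\e^{-\cL}$. In view of~\eqref{eq:small}, we may apply~\eqref{eq:transfer} to~$W\Sigma$ with an error~$O(n^{-1/3})$. Hence
\begin{equation}\label{eq:few}
\ssum{z\in\cB_0\\ \omega(z)<\cL}W(z)\leq 2^\cL\sum_{z\in\cB_0}W(z)\Sigma(z)\ll Mn\Big(\frac2\e\Big)^\cL.
\end{equation}

\subsection{Averaging over conjugations}

Let~$K=\lfloor\cL/(\e^2C_2)\rfloor\geq 1$. For each~$p\in\cP$, fix a factorization~$p=\pi_p\overline{\pi_p}$ in~$\ZZ[i]$.

Suppose that~$a\in\cA_K$ and~$\xi_a(z)=1$. For each~$p\mid a$, exactly one of~$\pi_p$ and~$\overline{\pi_p}$ divides~$z$, and it does so exactly once. Let~$\alpha$ be the product of these divisors, and put~$\zeta_a(z)=\overline\alpha/\alpha$. We record three facts.
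\begin{itemize}
\item The map~$z\mapsto\zeta_a(z)z$ is an involution of the set of lattice points on the circle through~$z$.
\item The number~$\zeta_a(z)$ depends only on~$z$ modulo~$a$, and~$a\zeta_a(z)\in\ZZ[i]$.
\item If~$a'\in\cA_K$, $a'\neq a$ and~$\xi_{a'}(z)=1$, then~$\zeta_a(z)/\zeta_{a'}(z)$ is not a unit of~$\ZZ[i]$. Indeed, it has non-zero valuation at~$\pi_p$ for any~$p$ dividing exactly one of~$a$ and~$a'$.
\end{itemize}
Define
$$ \Phi(z)=\ssum{a\in\cA_K\\ \xi_a(z)=1}F(\zeta_a(z)z). $$
By the first fact, on every circle we have
$$ \sum_{|z|^2=m}\Phi(z)=\binom\omega K\sum_{|z|^2=m}F(z). $$
If~$\omega\geq\cL$, the binomial coefficient is at least~$(\cL/K)^K$. By~\eqref{eq:mass} and the Cauchy--Schwarz inequality, the circles with~$\omega\geq\cL$ therefore contribute
\begin{equation}\label{eq:many}
\ll\Big(\frac K\cL\Big)^K(Mn)^{1/2}\Big(\sum_{z\in\ZZ^2}W(z)|\Phi(z)|^2\Big)^{1/2}.
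\end{equation}
We have used the positivity of~$W$ to drop the conditions~$|z|^2\leq n$ and~$\omega(z)\geq\cL$.

We expand the square as a sum over~$a,a'\in\cA_K$. All the terms are supported in~$\cB_0$. By~\eqref{eq:transfer} and~\eqref{eq:moments}, the terms with~$a=a'$ contribute
$$ \ll Mn\Big(\frac{\e C_2\cL}K\Big)^K. $$
For~$a\neq a'$, we split the sum over~$z$ into classes modulo~$Q=(aa')^2\leq Y^{4K}$. On each class,~$\xi_a\xi_{a'}$ is constant. If it equals~$1$, then~$\zeta_a$ and~$\zeta_{a'}$ are constant too, and by the second and third facts Lemma~\ref{le:correlation} applies. There are at most~$Y^{2K}$ pairs~$(a,a')$, and~$Q^2$ classes for each. By~\eqref{eq:small}, these terms contribute
$$ \ll Y^{30K}Mn\,\delta^{\gamma/64}\ll Mn. $$
It follows that~\eqref{eq:many} is
$$ \ll Mn\Big(\frac{\e C_2K}\cL\Big)^{K/2}\leq Mn\,\e^{-K/2}. $$
Together with~\eqref{eq:few}, this proves Proposition~\ref{prop:circles}.

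\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

The sum to be estimated has modulus at most
$$ \sum_{0\leq m\leq n}r(n-m)\Big|\sum_{x^2+y^2=m}f(x)g(y)\Big|. $$
There are~$O(n/D)$ values of~$m$ for which~$n-m$ is zero or has a divisor~$w^2$ with~$w>D$. By the divisor bound, they contribute~$O(n^{1-\gamma/2})$, which is acceptable since~$\delta\geq 1/n$.

For the other values, we have~$r(n-m)\ll\nu_1(n-m)$ by Lemma~\ref{le:majorants}(a). We apply Proposition~\ref{prop:circles} with~$\cP$ the set of all split primes up to~$Y$. Then
$$ \cL=\tfrac14\log\log 1/\delta+O(1),\qquad M_1n\leq\sigma(n), $$
and the theorem follows with~$c=c_1/4$. \qed

\section{Proofs of Theorems~\ref{th:automatic}, \ref{th:multiplicative} and~\ref{th:linnik}}\label{sec:applications}

Implied constants may now depend on the sequences considered. For a bounded sequence~$a$, we write~$a^{[N]}$ for its restriction to~$\{1,\dotsc,N\}$, extended by zero. We use the following results, which we state in our normalization.

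\begin{lemma}\label{le:uniform}\hfill
\begin{enumerate}[(a)]
\item \cite[Theorem~A]{BKM} If~$a$ is automatic and well distributed with mean~$0$, then~$\|a^{[N]}\|_{U^3}\ll N^{1/2-\eta}$ for some~$\eta=\eta(a)>0$.
\item \cite[Theorem~2.5]{FH} If~$a$ is multiplicative, bounded by~$1$, and well distributed with mean~$0$, then~$\|a^{[N]}\|_{U^3}=o(N^{1/2})$.
\item \cite{Lachand} If~$a(x)=\ind_{P^+(x)\leq N^{1/u}}-\rho(u)$, then~$\|a^{[N]}\|_{U^3}=o(N^{1/2})$, uniformly for bounded~$u\geq 1$.
\end{enumerate}
\end{lemma}

Part~(c) is obtained by expanding the norm, and applying the asymptotic formula of~\cite[Theorem~1.1]{Lachand} to each subfamily of the eight forms~$x+\tau\cdot h$. The main terms cancel.

The number of solutions of~\eqref{eq:lagrange} with a zero coordinate is~$O(n^{1/2+\ee})$. Hence
\begin{equation}\label{eq:positive}
{\sum}^*\,1=\frac{r_4(n)}{16}+O(n^{1/2+\ee}).
\end{equation}
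We also use the identity
\begin{equation}\label{eq:telescope}
\prod_{i=1}^4a_i(x_i)-\prod_{i=1}^4a_i'(x_i)=\sum_{i=1}^4\big(a_i(x_i)-a_i'(x_i)\big)\prod_{j<i}a_j'(x_j)\prod_{j>i}a_j(x_j).
\end{equation}
Since~\eqref{eq:lagrange} is symmetric, Theorem~\ref{th:main} applies to each term on the right, after restricting to positive variables and dividing by a constant.

\begin{proof}[Proof of Theorem~\ref{th:automatic}]
We take~$a_i'=\alpha_i$ in~\eqref{eq:telescope}. The sequence~$a_i-\alpha_i$ is automatic and well distributed with mean~$0$. By Lemma~\ref{le:uniform}(a), Theorem~\ref{th:main} applies with~$\delta=n^{-\eta'}$ for some~$\eta'>0$. Each term thus contributes~$O(\sigma(n)(\log n)^{-c})$, and we conclude by~\eqref{eq:jacobi} and~\eqref{eq:positive}.
\end{proof}

By~\cite[Theorem~C]{BKM}, an arbitrary automatic sequence~$a$ has a \emph{structured part}~$a_{\rm str}$ such that~$a-a_{\rm str}$ satisfies the bound of Lemma~\ref{le:uniform}(a). This part is a function of a periodic sequence, a forward synchronizing sequence and a backward synchronizing sequence. Taking~$a_i'=a_{i,\rm str}$ in~\eqref{eq:telescope}, we obtain for any four automatic sequences
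$$ {\sum}^*\prod_{i=1}^4a_i(x_i)={\sum}^*\prod_{i=1}^4a_{i,\rm str}(x_i)+O\Big(\frac{\sigma(n)}{(\log n)^c}\Big). $$
This is the statement announced in the third remark.

\begin{proof}[Proof of Theorem~\ref{th:multiplicative}]
For~(i), write~$n^{1/(2u)}=N^{1/u'}$, so that~$u'\to u$; the case~$u=1$ is~\eqref{eq:positive}. In~\eqref{eq:telescope}, let~$a_i$ be the indicator of the condition~$P^+(x)\leq N^{1/u'}$, and let~$a_i'=\rho(u')$. By Lemma~\ref{le:uniform}(c), Theorem~\ref{th:main} applies with~$\delta=o(1)$. The result follows from~\eqref{eq:jacobi}, \eqref{eq:positive} and the continuity of~$\rho$. Part~(ii) follows directly from Theorem~\ref{th:main} and Lemma~\ref{le:uniform}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:linnik}]
Linnik's asymptotic formula~\cite{Linnik} implies that for large~$n$,
\begin{equation}\label{eq:linnik}
R(n)\asymp\frac n{\log n}\prod_{p|n}\Big(1-\frac{\chi(p)}p\Big)=\frac{M_2n}{\log n}.
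\end{equation}
We write~$a_1(x)a_2(y)-\alpha_1\alpha_2=(a_1(x)-\alpha_1)a_2(y)+\alpha_1(a_2(y)-\alpha_2)$. By Lemma~\ref{le:uniform}(a) and symmetry, it suffices to bound
$$ S=\sum_{p\leq n}\Big|\sum_{x^2+y^2=n-p}f(x)g(y)\Big|, $$
where~$|g|\leq 1$ and~$f$ is $(n,\delta)$-uniform with~$\delta=n^{-\eta'}$.

Let~$\cP$ be the set of split primes up to~$Y$ which do not divide~$n$. Since~$\sum_{p|n}1/p\ll\log\log\log n$, we have~$\cL\geq\frac15\log\log n$ for large~$n$. The primes~$p\leq D$ contribute~$O(Dn^\ee)$ to~$S$. For the others, we apply Lemma~\ref{le:majorants}(b) and Proposition~\ref{prop:circles}, and obtain
$$ S\ll Dn^\ee+\frac{M_2n}{\log D}(\log n)^{-c_1/5}. $$
By~\eqref{eq:linnik}, this is~$\ll R(n)(\log n)^{-c_1/5}$, as required.
\end{proof}

\end{document}
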